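\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\title{Shock Prevention and Pulse Decay for Nonlinear Paraxial Waves in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Khokhlov--Zabolotskaya equation, which governs sound beams of finite amplitude, in a lossless random medium that is white in the range variable and smooth and stationary in the transverse ones. The medium acts as a transport noise that conserves the energy. Without it, arbitrarily small pulses break in one and in two transverse dimensions. We prove that every such medium, however weak, prevents this: a small pulse stays smooth forever and is asymptotic to a linear wave, outside an event whose probability is smaller than any power of the amplitude. Pulses of any size behave in the same way in a strong medium with a short correlation length. The proof rests on a dispersive estimate for individual realizations of the It\^o--Schr\"odinger propagator. It shows that the peak of a linear pulse decays like $z^{-1-3d/4}$ in transverse dimension $d$, up to an arbitrarily small loss in the exponent, whereas the free rate is $z^{-d/2}$.
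\end{abstract}

\section{Introduction}\label{intro}

Intense sound often has to cross a heterogeneous medium. Sonic booms travel through the turbulent boundary layer of the atmosphere, and therapeutic ultrasound through tissue. Two mechanisms then compete. The nonlinearity steepens the wave until a shock appears, while the heterogeneities spread its energy over many directions and arrival times.

The first mechanism is well understood. For a collimated beam it is described by the Khokhlov--Zabolotskaya (KZ) equation \cite{ZK}, also called the dispersionless Kadomtsev--Petviashvili equation. In one and two transverse dimensions, diffraction is too weak to stop the steepening, and even small pulses break. We refer to \cite{Ro,MS,GKE} for the formation of these singularities.

The effect of the second mechanism on the first has long been debated. Plotkin and George \cite{PG} argued that scattering acts on a weak shock like a viscosity. Ffowcs Williams and Howe \cite{FH} objected that such a diffusion describes the average of sharp fronts with random positions, and not the wave seen in one realization. Simulations of the KZ equation in random media \cite{BB,Av} show in addition that random focusing amplifies the wave locally. The question is thus whether scattering can prevent shocks in a given realization of the medium, with no absorption at all.

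This is an instance of a basic problem in regularization by noise, because the medium enters the equation as a Stratonovich transport term. A spatially constant noise of this type cannot prevent blow-up \cite{FGP}, and shocks of the Burgers equation survive under classes of space-dependent ones \cite{ABT}. Global smoothness with high probability is known for viscous equations driven by a strong small-scale transport noise, notably the Navier--Stokes equations \cite{FL,Ag}. For the Euler equations, the global results of \cite{GV,BMX} use noises that do not conserve the energy, and in \cite{JR} a strong pseudo-differential noise delays a possible blow-up until a prescribed finite time. We know of no inviscid equation whose solutions form shocks and for which a linear, energy-conserving transport noise has been shown in the literature to keep them smooth forever.

The available linear theory does not suffice for this purpose. The linearized model is the It\^o--Schr\"odinger equation \cite{DP,GS1}. Its second moments give the spreading of the mean intensity \cite{JK}, but higher moments have been analyzed in limiting regimes, such as weak coupling or geometrical optics \cite{PRS,GS2,GK,BN}. The dispersive estimates of \cite{FX,FXZ} concern a small localized noise and reproduce the free decay. What is needed here is a decay of the supremum norm that is faster than the free one, in a fixed medium and at arbitrarily large distances.

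We prove such a bound and use it to answer the question for the white-noise model
\begin{equation}\label{KZ}
\partial_\tau\big(du-u\,\partial_\tau u\,dz-\partial_\tau u\circ dB(z,x)\big)=\tfrac12\Delta_xu\,dz,\qquad z>0,\quad(\tau,x)\in\R\times\R^d,
\end{equation}
with $d\in\{1,2\}$. Here $u$ is the pressure, $z$ the range, $\tau$ the retarded time, and $x$ the transverse position. The Brownian field $B$ represents the accumulated fluctuations of the sound speed. We take \eqref{KZ} as the model and do not derive it from the Euler equations.

The mechanism can be read from the rays. Their slopes diffuse and are of order $z^{1/2}$. Their positions are then of order $z^{3/2}$ and their delays of order $z^2$. If the energy is evenly distributed over this region, the amplitude is of order $z^{-\gamma}$, with
\[
\gamma:=1+\frac{3d}4 .
\]
This rate is integrable and the free rate $z^{-d/2}$ is not. For $d=1$ the spreading in $\tau$ is indispensable. The main difficulty is to show that the even distribution holds in single realizations. Two further points need care: the transverse derivatives of the wave grow with $z$, and the nonlinearity creates low frequencies, which are scattered very slowly.

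Section \ref{main} contains the hypotheses and the theorems, and Section \ref{outline} reduces them to three propositions on the linear flow. Solutions are constructed in Section \ref{exist}, and Section \ref{tech} collects three lemmas. The propositions are proved in Sections \ref{sec1}, \ref{sec2} and \ref{sec3}, and the theorems in Section \ref{final}. Section \ref{secbreak} treats the homogeneous medium.

\section{Preliminaries and main results}\label{main}

We write $y=(\tau,x)$ and $\jb{a}=(1+|a|^2)^{1/2}$. The norm of $L^q(\R^{1+d})$ is $\|\cdot\|_q$, with $\|\cdot\|=\|\cdot\|_2$, and the inner product is antilinear in its first argument. For a random variable $X$ we set $\E_q[X]=(\E|X|^q)^{1/q}$. The Fourier variables are identified with the operators $\omega=-i\partial_\tau$ and $\xi=-i\nabla_x$, and
\[
h:=\frac{|\xi|^2}{2\omega},\qquad U(z):=e^{izh}.
\]
Thus $ih=\frac12\partial_\tau^{-1}\Delta_x$, and $U(z)$ is unitary on every Sobolev space $H^M=H^M(\R^{1+d})$.

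\subsection{Assumptions}

\paragraph{The incoming pulse.} We take $u(0)=\partial_\tau\phi_0$, where the potential $\phi_0$ is real, deterministic, and belongs to $H^\infty=\bigcap_MH^M$. No further localization is required.

\paragraph{The random medium.} The field $B$ is real, centered and Gaussian, with
\[
\E[B(z,x)B(z',x')]=\min(z,z')\,R(x-x'),\qquad R(x)=\int_{\R^d}e^{ip\cdot x}\rho(p)\,dp .
\]
The power spectrum $\rho\ge0$ is even, $R(0)>0$, and $\rho(p)\le C_N\jb p^{-N}$ for all $N$. In particular the matrix $\Sigma=\int pp^T\rho(p)dp$ is positive definite. We fix a real even Schwartz function $\theta$ with $\jb p^2\rho\le\theta^2$, obtained for instance by mollifying the local supremum of $\jb p\sqrt\rho$. All constants may depend on $\rho$.

We expand $B=\sum_ke_k(x)\beta_k(z)$, with independent Brownian motions $\beta_k$ generating the filtration $(\mathcal F_z)$ and real smooth $e_k$ such that $\sum_ke_k(x)e_k(x')=R(x-x')$. Then $\sum_k|\partial^le_k|^2$ is a finite constant for each multi-index $l$, and
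\begin{equation}\label{cov}
\sum_k|\ell(e_kv)|^2=\int\rho(p)\,|\ell(e^{ip\cdot x}v)|^2dp
\end{equation}
for $v\in H^M$ and every bounded linear functional $\ell$ on $H^M$.

\subsection{The stochastic KZ equation}

Let $L_k=e_k\partial_\tau$. In terms of the potential, $u=\partial_\tau\phi$, the It\^o form of \eqref{KZ} is
\begin{equation}\label{pot}
d\phi=\Big(ih\phi+\frac{R(0)}2\partial_\tau^2\phi+\frac12(\partial_\tau\phi)^2\Big)dz+\sum_kL_k\phi\,d\beta_k,\qquad\phi(0)=\phi_0 .
\end{equation}

\begin{defi}
A smooth solution on $[0,\zeta)$, where $\zeta$ is a stopping time, is an adapted process with paths in $C([0,\zeta),H^\infty)$ that satisfies \eqref{pot} in every $H^M$, in the mild sense with respect to the group $U$.
\end{defi}

\begin{prop}[Local theory]\label{local}
There is a unique maximal smooth solution, defined on $[0,z_*)$ with $z_*>0$. Almost surely $\|u(z)\|$ is constant, and $z_*<\infty$ implies $\int_0^{z_*}\|\nabla_{\tau,x}u\|_\infty dz=\infty$. The same holds when $B=0$.
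\end{prop}

We say that the wave \emph{breaks} if $z_*<\infty$. The next statement is included only for comparison. It follows from the classical averaging argument of Sideris \cite{Si}.

\begin{prop}[Breaking in a homogeneous medium]\label{break}
Let $B=0$. If $\phi_0\in C_c^\infty$ is not zero and $\int e^{-\tau}\phi_0\,dy\ge0$, then $z_*<\infty$.
\end{prop}

The condition does not involve the amplitude, and for any nonzero $\phi_0\in C_c^\infty$ it is met by $\phi_0$ or by $-\phi_0$.

We denote by $S(z)$ the propagator of \eqref{pot} without the quadratic term. It is a random unitary operator on $L^2$, see Section \ref{exist}.

\subsection{Main results}

\begin{thm}[Shock prevention]\label{th1}
Let $d\in\{1,2\}$. For every $k\ge1$ there are $M$ and $C$ such that the following holds for all $\phi_0\in H^\infty$.
\begin{enumerate}
\item With probability at least $1-C\|\phi_0\|_{H^M}^k$, we have $z_*=\infty$,
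\[
\int_0^\infty\big(\|u(z)\|_\infty+\|\partial_\tau u(z)\|_\infty\big)dz<\infty,
\]
and $\|u(z)-S(z)u_+\|\to0$ as $z\to\infty$, for some random $u_+\in L^2$.
\item If $R$ is replaced by $\ell^{-2}R(\cdot/\ell)$ with $0<\ell\le1$, the same conclusions hold with probability at least $1-C\big(\ell^{2-d/2}\|\phi_0\|_{H^M}\big)^k$.
\end{enumerate}
\end{thm}

For $\phi_0$ as in Proposition \ref{break}, the pulse $\e\phi_0$ therefore breaks for every $\e>0$ in the homogeneous medium, and with probability $O(\e^\infty)$ in the random one. The second theorem identifies the rate of the underlying linear decay.

\begin{thm}[Decay of linear pulses]\label{th2}
Let $d\in\{1,2\}$, and let $f\ne0$ be a Schwartz function whose frequencies $\omega$ lie in a compact subset of $\R\setminus\{0\}$. For all $k\ge1$ and $\e>0$,
\[
\E_k\big[\|S(z)f\|_\infty\big]\le C\jb z^{-\gamma+\e},\qquad z\ge0 .
\]
The exponent is sharp: $\sup_{z\ge1}\Pro\big(\|S(z)f\|_\infty\le\delta z^{-\gamma}\big)\to0$ as $\delta\to0$.
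\end{thm}

For the nonlinear wave we prove only the integrability stated in Theorem \ref{th1}, and not the rate $z^{-\gamma}$.

\section{Outline of the proof}\label{outline}

The linear flow conserves the frequency $\omega$, so we can treat each dyadic band separately. Let $S_\mu(t)$ be the propagator of
\begin{equation}\label{lin}
dv=\Big(i\mu h-\frac{R(0)}2\omega^2\Big)v\,dt+\sum_kL_kv\,d\beta_k,\qquad\mu>0 .
\end{equation}
By Brownian scaling, the following processes in $z$ have the same law:
\begin{equation}\label{scale}
S(z)\big[f(\lambda\,\cdot,\cdot)\big](\tau,x)\quad\text{and}\quad\big[S_\mu(\lambda^2z)f\big](\lambda\tau,x),\qquad\mu=\lambda^{-3}.
\end{equation}
Negative frequencies are reached by complex conjugation. It is thus enough to work in the invariant subspaces $\calH\subset\calH'$ of complex $L^2$ functions with $\omega\in[1/2,2]$ and $\omega\in[1/4,4]$, respectively. Low frequencies correspond to large $\mu$, and there the dependence on $\mu$ matters. High frequencies may cost any power of $\lambda$, since the energy estimates control all derivatives in $\tau$. Accordingly,
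\[
X\lesssim Y\quad\text{means}\quad X\le C(1+\mu^{-1})^C\,Y,
\]
where $C$ may depend on fixed exponents such as $q,\e,N$, but not on $\mu$, on the times, or on the functions. Note that $1\lesssim\mu$.

Fix smooth cutoffs $w$ on $\R^{1+d}$ and $\chi$ on $\R^d$, with values in $[0,1]$, supported in the unit ball and equal to one near the origin. Fix also $\chi_0\in C_c^\infty((1/4,4),[0,1])$ equal to one on $[1/2,2]$. The cell of phase space that the rays explore in a time $T\ge1$ is described by
\[
J_T:=w\Big(\frac\tau{\mu T^2},\frac x{\mu T^{3/2}}\Big)\,\chi\Big(\frac\xi{T^{1/2}}\Big).
\]
Its volume is proportional to $T^{2d+2}$. The first step shows that, over a slightly longer time, the energy in this cell is diluted by the ratio of the volumes, in moments of all orders.

\begin{prop}[Dilution over one scale]\label{P1}
Let $\delta_0=1/600$, $q\ge2$ and $1\le T\le t\le T^{1+\delta_0}$. If $f\in\calH'$ has its Fourier transform supported in $|\xi|\le t^{3/4}$, then
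\[
\E_q\big[\|J_TS_\mu(t)f\|\big]\lesssim(T/t)^{d+1}\|f\| .
\]
\end{prop}

The energy in the cell is, up to a small error, a deterministic term plus a martingale. The martingale is small unless the wave stays concentrated within a correlation length. We exclude this by an interaction Morawetz inequality, a tool from deterministic dispersive equations \cite{CKSTT,PV}.

The gain in Proposition \ref{P1} is a small power of $T$, but its exponent is the right one, so iterating it over scales loses almost nothing. This is in the spirit of large-scale regularity theory \cite{AL}, which is applied to transport noise in \cite{Ag}. To state the outcome, define the wave packets
\[
\pi(g)\psi(\tau,x):=\psi\big(\tau-\tau_0-P\cdot(x-x_0),\,x-x_0\big),\qquad g=(\tau_0,x_0,P)\in\R^{1+2d},
\]
and the Schwartz norms $\|\psi\|_{(N)}=\sum_{|l|+|l'|\le N}\|y^l\partial_y^{l'}\psi\|$.

\begin{prop}[Delocalization in phase space]\label{P2}
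For $q\ge2$ and $\e>0$ there is $N$ with the following property. For $t\ge0$, $f\in\calH$ and a Schwartz function $\psi\in\calH'$, the function $H(g)=\E_q[\langle\pi(g)\psi,S_\mu(t)f\rangle]$ satisfies
\begin{align}
\int\sup_{\tau_0,x_0}H(\tau_0,x_0,P)^2\,dP&\lesssim(\mu\jb t)^\e\jb t^{-2\gamma}\|\psi\|_{(N)}^2\|f\|^2,\label{H1}\\
\int H(g)^2\,dg&\lesssim(\mu\jb t)^{10}\|\psi\|_{(N)}^2\|f\|^2.\label{H2}
\end{align}
\end{prop}

The value of the wave at a point is a superposition of packets with all slopes $P$. The last few scattering events give them random phases, so that their squares add up, as in \eqref{H1}. This leads to an estimate that costs no transverse derivative.

\begin{prop}[Dispersive estimate]\label{P3}
There is $c>0$ such that, for $2\le q<\infty$, $t\ge0$ and every Schwartz function $f\in\calH$,
\[
\E_q\big[\|S_\mu(t)f\|_q\big]\lesssim e^{-ct}\|U(\mu t)f\|_{L^2_\omega L^q_x}+(\mu\jb t)^{16/q}\min\big(\mu^{-d/2},\jb t^{-\gamma}\big)\|f\| .
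\]
\end{prop}

The proof uses a Born expansion stopped at a finite order, with a remainder that contains the exact solution and is controlled with the help of the volume of the simplex. A truncation of this kind is used for paraxial waves in \cite[Section 6]{GP}. The factor $\mu^{-d/2}$ allows us to sum over the low frequencies. Theorem \ref{th1} then follows from Duhamel's formula, because the nonlinear term at range $s$ is independent of the medium beyond $s$.

\section{Existence theory and estimates}\label{exist}

We use the standard theory of stochastic evolution equations in Hilbert spaces \cite[Chapter 7]{DZ}: given a strongly continuous semigroup and locally Lipschitz coefficients, there is a unique continuous mild solution up to the explosion of its norm. The Burkholder--Davis--Gundy inequality is abbreviated BDG.

\paragraph{The linear propagator.} Let $\Pi_n=\mathbf 1_{|\omega|\le n}$. On $\Pi_nL^2$ the noise coefficients of \eqref{lin} are bounded, and It\^o's formula shows that inner products of solutions are conserved. Hence $S_\mu(t)$ extends to a random isometry of $L^2$, strongly continuous in $t$ and commuting with functions of $\omega$. With
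\[
G(t):=e^{-tR(0)\omega^2/2}\,U(\mu t),
\]
it is the sum of the Born series, whose terms are $S^{(0)}=G$ and
\begin{equation}\label{born}
S^{(j)}(t)f=\sum_k\int_0^tG(t-s)L_kS^{(j-1)}(s)f\,d\beta_k(s).
\end{equation}
Let $\mathcal Cf(\tau,x)=\overline{f(-\tau,x)}$, so that $\mathcal CG\mathcal C=G^*$ and $\mathcal CL_k\mathcal C=L_k^*$. Reversing time in the multiple Wiener integrals gives, for fixed $t$,
\begin{equation}\label{recip}
S_\mu(t)^*\overset{\rm law}=\mathcal CS_\mu(t)\mathcal C .
\end{equation}
In particular $S_\mu(t)$ is almost surely unitary. The propagator from $s$ to $t$ is $S_\mu(t,s)=S_\mu(t)S_\mu(s)^*$, and $S_\mu(s+\cdot,s)$ is a copy of $S_\mu$ independent of $\mathcal F_s$. Applying It\^o's formula to $\langle S(z)f,\phi(z)\rangle$ with $f\in\Pi_nH^\infty$, we see that smooth solutions satisfy
\begin{equation}\label{duh}
u(z)=S(z)\partial_\tau\phi_0+\frac12\int_0^zS(z,s)\,\partial_\tau(u^2)(s)\,ds .
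\end{equation}

\paragraph{Energy estimates.} Let $v$ solve \eqref{lin} with an additional drift $F$, and let $Z$ be a differential operator with polynomial coefficients. Since $ih$ and $L_k$ are skew-adjoint, and $ZL_k^2=L_k^2Z+2L_k[Z,L_k]+[[Z,L_k],L_k]$, It\^o's formula reads
\begin{equation}\label{ito}
\begin{split}
d\|Zv\|^2={}&2\Re\langle Zv,[Z,i\mu h]v+ZF\rangle\,dt+2\sum_k\Re\langle Zv,[Z,L_k]v\rangle\,d\beta_k\\
&+\sum_k\Big(\|[Z,L_k]v\|^2+\Re\langle Zv,[[Z,L_k],L_k]v\rangle\Big)dt .
\end{split}
\end{equation}
To absorb the growth of the transverse derivatives, we set
\[
\calN_M(z)^2:=\sum_{j+|l|\le M}\jb z^{-2|l|}\|\partial_\tau^j\partial_x^l\phi(z)\|^2,\qquad\Lambda(z):=\|\partial_\tau u\|_\infty+\jb z^{-1}\|\nabla_xu\|_\infty,
\]
and we normalize the Sobolev norm so that $\calN_M(0)=\|\phi_0\|_{H^M}$.

\begin{lem}\label{energy}
If $\phi$ is a smooth solution on $[0,\zeta)$ and $\int_0^\zeta\Lambda\,dz\le K$ almost surely, then $\E_q[\sup_{z<\zeta}\calN_M(z)]\le C_{q,M,K}\|\phi_0\|_{H^M}$ for all $q$ and $M$.
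\end{lem}

\begin{proof}
Use \eqref{ito} with $F=u^2/2$ and $Z=\partial_\tau^j(\jb z^{-1}\partial_x)^l$. The derivative of the weight has a favorable sign, and $[Z,h]=0$. Each commutation with $L_k$ removes at least one factor $\jb z^{-1}\partial_x$ and adds one $\partial_\tau$. The last line of \eqref{ito} is therefore at most $C\jb z^{-2}\calN_M^2\,dz$, and the quadratic variation of the martingale is at most $C\jb z^{-2}\calN_M^4\,dz$.

Next, $|\langle Z\phi,Z(u^2)\rangle|\le C\Lambda\calN_M^2$. For $Z=1$ this follows from $\int\phi u^2=-\frac12\int\phi^2\partial_\tau u$. Otherwise $Z(u^2)$ is the sum of $2u\,\partial_\tau Z\phi$, which we integrate by parts, and of products in which both factors $u$ are differentiated. After dilating $x$ by $\jb z$, we bound these by Moser's inequality
\[
\|\partial^lf\,\partial^{l'}g\|\le C\big(\|f\|_\infty\|g\|_{H^{|l|+|l'|}}+\|g\|_\infty\|f\|_{H^{|l|+|l'|}}\big),
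\]
where $f$ and $g$ are first derivatives of $u$.

For $\delta>0$, It\^o's formula for $\log(\delta+\calN_M^2)$ now gives $\calN_M(z)^2\le C(\delta+\calN_M(0)^2)e^{X(z)}$ on $[0,\zeta)$. Here $X$ is a continuous martingale started at zero, whose total quadratic variation is bounded independently of $\delta$. Its supremum has Gaussian tails, and we let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $\varphi$ be a Lipschitz cutoff equal to one on $[0,1]$ and to zero on $[2,\infty)$. Replace $\phi_0$ by $\Pi_n\phi_0$ and the quadratic term by
\[
F_n(\phi)=\tfrac12\varphi\big(\|\phi\|_{H^4}/K\big)\,\Pi_n(\partial_\tau\phi)^2 .
\]
The coefficients are then locally Lipschitz on $\Pi_nH^M$ for $M\ge4$. The proof of Lemma \ref{energy} applies with $\Lambda$ replaced by $\varphi\Lambda\le CK$. The solutions $\phi^n$ are thus global, and all moments of $\sup_{z\le z_0}\|\phi^n\|_{H^M}$ are bounded uniformly in $n$, for every $z_0$.

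Let $n\le n'$ and $D=\phi^n-\phi^{n'}$. As long as both $H^6$ norms stay below $K'$,
\[
\langle D,F_n(\phi^n)-F_{n'}(\phi^{n'})\rangle_{H^4}\le C_{K,K'}\big(\|D\|_{H^4}^2+n^{-2}\big).
\]
Indeed, removing the projections costs $C/n$ in $H^4$, the cutoff is Lipschitz, and the top-order part of $(\partial_\tau\phi^n+\partial_\tau\phi^{n'})\partial_\tau D$ is integrated by parts. We apply \eqref{ito}, BDG and Gronwall's lemma, and then let $K'\to\infty$. This shows that $(\phi^n)$ is Cauchy in probability in $C([0,z_0],H^4)$, and by interpolation in $C([0,z_0],H^M)$ for all $M$.

The limit solves \eqref{pot} until its $H^4$ norm reaches $K$, and the same difference estimate gives uniqueness. Letting $K\to\infty$ defines the maximal solution, whose $H^4$ norm is unbounded if $z_*<\infty$. Lemma \ref{energy}, applied up to the first time when $\int\Lambda$ reaches a given level, yields the blow-up criterion. Finally, \eqref{ito} with $Z=\partial_\tau$ shows that $\|u\|$ is constant.
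\end{proof}

\section{Technical results on the linear propagator}\label{tech}

From here to the end of Section \ref{sec3} we write $S$ for $S_\mu$. We begin with the Galilean invariance.

\begin{lem}\label{gal}
For $g=(\tau_0,x_0,P)$ let $g'=(\tau_0-\mu t|P|^2/2,\,x_0-\mu tP,\,P)$. Then $\pi(g)^*S(t)f$ and $S(t)\pi(g')^*f$ have the same law.
\end{lem}

\begin{proof}
If $v$ solves \eqref{lin}, then $v(t,\tau+P\cdot x+\mu t|P|^2/2,\,x+\mu tP)$ solves it with the noise $\int_0^tdB(s,x+\mu sP)$, which has the law of $B$. The law is also invariant under translations in $(\tau,x)$. Since $\pi(g)^*v(\tau,x)=v(\tau+\tau_0+P\cdot x,\,x+x_0)$, the claim follows.
\end{proof}

The second lemma says that the wave does not leave the region explored by the rays. To a monomial $Z=(\tau/\mu)^j(x/\mu)^l\xi^{l'}$ we assign the degree $\deg Z=2j+\frac32|l|+\frac12|l'|$, and for $t\ge1$ we set
\[
|\psi|_{n,t}^2:=\sum_{\deg Z\le n}t^{-2\deg Z}\|Z\psi\|^2 .
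\]
Write $J_T=w\chi$ for short. Then $1-J_T^*J_T=(1-\chi)+\chi(1-w^2)+\chi w^2(1-\chi)$, so that for all integers $n\ge1$,
\begin{equation}\label{tail}
\|(1-J_T^*J_T)\psi\|\le C_n(t/T)^{n/2}|\psi|_{2n,t},\qquad T\ge t\ge1 .
\end{equation}

\begin{lem}\label{weights}
Let $\psi\in\calH'$ be a Schwartz function, $t\ge1$ and $0\le s\le t$. Then $\E_q[|S(s)\psi|_{n,t}]\lesssim|\psi|_{n,t}$ for all $n$ and $q$, and likewise for $S(s)^*$.
\end{lem}

\begin{proof}
By \eqref{recip} it is enough to treat $S$, and we may take $q\ge4$. We compute the commutators with $\tau=i\partial_\omega$ and $x=i\nabla_\xi$, recalling that smooth functions of $\omega$ are bounded on $\calH'$.

A term of $[Z,i\mu h]$ in which $a$ derivatives in $\omega$ and $b$ derivatives in $\xi$ fall on $h$ carries the factor $\mu^{1-a-b}\lesssim1$. Its degree is at most $\deg Z+1-2a-2b\le\deg Z-1$, and reordering the factors only lowers the degree. Similarly, $[Z,L_k]$ is a combination of monomials of degree at most $\deg Z-\frac12$, multiplied by $e_k$ or one of its derivatives. The double commutator has degree at most $\deg Z-1$ and contains two such factors.

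In particular \eqref{lin} is well posed for the norms $|\cdot|_{n,t}$, and $Y_n=\sup_{s\le t}\E_q[|S(s)\psi|_{n,t}]$ is finite. We integrate \eqref{ito}, multiply by $t^{-2\deg Z}$ and take the $L^{q/2}(\Omega)$ norm. By BDG,
\[
Y_n^2\lesssim|\psi|_{n,t}^2+Y_nY_{n-1/2},\qquad n=\tfrac12,1,\tfrac32,\dots
\]
Since $Y_0=\|\psi\|$, the lemma follows by induction.
\end{proof}

The third lemma rules out a lasting concentration. Let $\m(v)=\sup_{r\in\R}\|\mathbf 1_{r\le x_1\le r+1}v\|^2$.

\begin{lem}\label{mora}
If $f\in\calH'\cap H^\infty$ and $\|f\|=1$, then for all $q\ge1$,
\[
\E_q\Big[\int_0^t\m(S(s)f)^6ds\Big]\lesssim\|\xi f\|+t^{1/2}.
\]
\end{lem}

\begin{proof}
Let $f_\omega$ be the unitary Fourier transform of $f$ in $\tau$. We apply the inequalities of Jensen and Minkowski with the probability measure $\|f_\omega\|_{L^2_x}^2d\omega$. This reduces the claim to a single frequency $\omega\in[1/4,4]$, that is, to a solution of
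\[
dv=-\tfrac i2a\Delta_xv\,ds+i\omega v\circ dB,\qquad a=\mu/\omega,\qquad\|v\|_{L^2_x}=1 .
\]
Let $n$, $j$ and $e$ be the functions of $r=x_1$ obtained by integrating $|v|^2$, $\operatorname{Im}(\bar v\partial_1v)$ and $|\partial_1v|^2$ in $x_2$, with no integration if $d=1$. Then $j^2\le en$, and
\[
dn=a\,\partial_rj\,ds,\qquad dj=a\,\partial_r\big(e-\tfrac14\partial_r^2n\big)ds+\omega\int|v|^2\,\partial_1dB\,dx_2 .
\]
Put $\Gamma(r)=\int_0^re^{-\sigma^2/2}d\sigma$ and $I=\iint\Gamma(r-r')j(r)n(r')\,drdr'$. The martingale part of $I$ has quadratic variation at most $Cs$, and the drift of $I$ is
\[
a\iint\Gamma'(r-r')\Big(j(r)j(r')-e(r)n(r')+\tfrac14\partial_r^2n(r)\,n(r')\Big)drdr' .
\]
Since $2j(r)j(r')\le e(r)n(r')+e(r')n(r)$, this is at most $-ca\mathcal D$, where $\mathcal D=\int k^2e^{-k^2/2}|\hat n(k)|^2dk$.

Moreover $|I|\le C\|\nabla v\|_{L^2_x}$. The process $\|\nabla v\|_{L^2_x}^2$ has a bounded drift and quadratic variation at most $C\|\nabla v\|_{L^2_x}^2ds$, so that $\E_q[\|\nabla v(t)\|_{L^2_x}]\le C(\|\nabla v(0)\|_{L^2_x}+t^{1/2})$. Hence
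\[
\E_q\Big[\int_0^t\mathcal D\,ds\Big]\lesssim\|\nabla v(0)\|_{L^2_x}+t^{1/2}.
\]
Finally $\hat n$ is bounded, so for every $\delta>0$,
\[
\m(v)^2\le C\iint\Gamma'(r-r')n(r)n(r')\,drdr'\le C(\delta+\delta^{-2}\mathcal D).
\]
Optimizing in $\delta$ gives $\m(v)^6\le C\mathcal D$.
\end{proof}

\section{Proof of Proposition \ref{P1}}\label{sec1}

Let $\|f\|=1$, $v(s)=S(s)f$ and $K=t/T$, so that $K^{12}\le t^{1/48}$. We describe operators on $\calH'$ by their kernels in the variables $(\omega,\xi)$ and $(\omega',\xi')$, and write $\nu=\omega-\omega'$ and $\eta=\xi-\xi'$. The compression $A_0$ of $J_T^*J_T$ to $\calH'$ has the kernel $Wa_0$, where
\[
W(\nu,\eta)=\mu^{d+1}T^{2+3d/2}W_1(\mu T^2\nu,\mu T^{3/2}\eta),\qquad a_0(\xi)=\chi\Big(\frac\xi{\sqrt T}\Big)\chi\Big(\frac{\xi-\eta}{\sqrt T}\Big),
\]
and $W_1$ is a fixed Schwartz function. By Schur's test, a kernel bounded by $|W|\,b(\nu,\eta)$ defines an operator of norm at most $\int|W|b\,d\nu d\eta$. This integral is bounded by a constant when $b$ is a power of
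\[
\Upsilon:=1+\mu T^2|\nu|+\mu T^{3/2}|\eta| .
\]

Consider an operator $A$ with kernel $Wa$, where $a$ is a function of $\xi$ with parameters $(\omega,\omega',\eta)$. It\^o's formula gives
\[
d\langle v,Av\rangle=\langle v,(\mathcal LA)v\rangle\,ds+\sum_k\langle v,[A,L_k]v\rangle\,d\beta_k .
\]
Since $\sum_ke_kAe_k=\int\rho(p)e^{-ip\cdot x}Ae^{ip\cdot x}dp$, the kernel of $\mathcal LA$ is $W$ times
\begin{equation}\label{gen}
i\Phi a-\frac{R(0)}2\nu^2a+\omega\omega'\int\rho(p)\big(a(\xi+p)-a(\xi)\big)dp,
\end{equation}
with
\[
\Phi(\xi)=\frac{\mu|\xi-\eta|^2}{2\omega'}-\frac{\mu|\xi|^2}{2\omega}=\frac{\mu\nu}{2\omega\omega'}|\xi|^2-\frac\mu{\omega'}\,\eta\cdot\xi+\frac{\mu|\eta|^2}{2\omega'} .
\]

\paragraph{The diffusion approximation.} Let $\mathsf b$ be an auxiliary Brownian motion with covariance $\omega\omega'\Sigma$ and expectation $\mathbf E$. Let $A_s$ be the operator with kernel $Wa_s$, where
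\[
a_s(\xi):=\mathbf E\Big[\exp\Big(i\int_0^s\Phi(\xi+\mathsf b_r)dr\Big)a_0(\xi+\mathsf b_s)\Big].
\]
By the Feynman--Kac formula, $\partial_sa_s=i\Phi a_s+\frac12\omega\omega'\,\Sigma:\nabla^2a_s$. We claim that
\begin{equation}\label{der}
|\nabla_\xi^ja_s|\le C\big(\Upsilon K^2t^{-1/2}\big)^j,\qquad0\le j\le3,\quad s\le t .
\end{equation}
Only paths with $|\xi+\mathsf b_s|\le\sqrt T$ contribute. For them $|\xi+\mathsf b_r|\le\sqrt t\,\Xi$, where $\Xi=1+2t^{-1/2}\sup_{r\le t}|\mathsf b_r|$ has bounded moments. The phase is quadratic in $\xi$. Its gradient is at most $C\mu t(|\nu|\sqrt t\,\Xi+|\eta|)\le C\Upsilon K^2t^{-1/2}\Xi$, and its Hessian is at most $C\Upsilon K^2/t$. Together with $|\nabla^ja_0|\le CT^{-j/2}$, this proves \eqref{der}.

We now apply It\^o's formula to $\langle v(s),A_{t-s}v(s)\rangle$, which is legitimate because $v(s)\in\calH'\cap H^\infty$. It yields
\begin{equation}\label{split}
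\|J_Tv(t)\|^2=\langle f,A_tf\rangle+\int_0^t\big\langle v(s),(\mathcal LA_r-\partial_rA_r)|_{r=t-s}\,v(s)\big\rangle ds+\mathsf M_t,
\end{equation}
with a martingale $\mathsf M$. Recall that $\rho$ is even, and note that $|\nu|\lesssim\Upsilon K^2t^{-2}$. A Taylor expansion in \eqref{gen} and \eqref{der} give $\|\mathcal LA_r-\partial_rA_r\|\lesssim K^6t^{-3/2}$. The integral in \eqref{split} is therefore $\lesssim K^6t^{-1/2}$.

\paragraph{The martingale.} The operator $e^{-ip\cdot x}[A_r,\omega e^{ip\cdot x}]$ has the kernel $W\cdot(\omega'a_r(\xi+p)-\omega a_r(\xi))$. By \eqref{der} it equals $p\cdot D_r+E_{r,p}$, where $D_r$ does not depend on $p$ and
\[
\|D_r\|\le CK^2t^{-1/2},\qquad\|E_{r,p}\|\lesssim\jb p^2K^4t^{-1}.
\]
For $v'\in L^2$ put $g(x)=\int\bar vv'd\tau$. By the Cauchy--Schwarz inequality,
\[
|\hat\theta*g|^2\le\Big(|\hat\theta|*\int|v|^2d\tau\Big)\Big(|\hat\theta|*\int|v'|^2d\tau\Big),
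\]
and the first factor is at most $C\m(v)$. Plancherel's theorem then gives
\[
\int|p|^2\rho(p)\,|\langle v,e^{ip\cdot x}v'\rangle|^2dp\le C\|\hat\theta*g\|_{L^2_x}^2\le C\m(v)\|v'\|^2 .
\]
We take for $v'$ the components of $D_rv$. In view of \eqref{cov}, the quadratic variation of $\mathsf M$ is
\[
\lesssim K^4t^{-1}\int_0^t\m(v(s))\,ds+K^8t^{-1}.
\]
H\"older's inequality and Lemma \ref{mora} give $\E_q[\int_0^t\m(v)ds]\lesssim t^{5/6}(t^{3/4})^{1/6}=t^{23/24}$. By BDG, $\E_q[\mathsf M_t]\lesssim K^4t^{-1/48}$.

\paragraph{The deterministic term.} Let $X_r=t^{-1/2}(\xi+\mathsf b_{tr})$ for $r\in[0,1]$. Up to a constant, the phase in $a_t$ is
\[
\int_0^1\big(\alpha|X_r|^2+b\cdot X_r\big)dr,\qquad\alpha=\frac{\mu t^2\nu}{2\omega\omega'},\quad b=-\frac{\mu t^{3/2}\eta}{\omega'} .
\]
The factor $a_0$ restricts the endpoint to $|X_1|\le K^{-1/2}$, an event of probability at most $CK^{-d/2}e^{-c|X_0|^2}$. We condition on such an endpoint and expand the bridge,
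\[
X_r=(1-r)X_0+rX_1+\sum_{n\ge1}\frac{\sqrt2\sin(n\pi r)}{n\pi}\,\zeta_n,
\]
with independent centered Gaussian vectors $\zeta_n$ of covariance $\omega\omega'\Sigma$. The phase becomes a constant plus $\sum_n\big(\alpha|\zeta_n|^2/(n\pi)^2+b_n\cdot\zeta_n\big)$, where $b_1=2\sqrt2\,\pi^{-2}b+O(|\alpha|\jb{X_0})$. For a standard real Gaussian variable $\zeta$,
\[
\big|\mathbf Ee^{i(\alpha'\zeta^2+b'\zeta)}\big|=(1+4\alpha'^2)^{-1/4}\exp\Big(-\frac{b'^2}{2(1+4\alpha'^2)}\Big).
\]
We use this in an eigenbasis of $\Sigma$ for $n\le10$, and bound the other factors by one. The conditional expectation of the exponential then has modulus at most
\[
C\jb\alpha^{-5}e^{-c|b_1|^2/\jb\alpha^2}\le C\jb{X_0}^3\jb\alpha^{-2}\jb b^{-3},
\]
because $\jb b\le C\jb\alpha\jb{X_0}(1+|b_1|/\jb\alpha)$. Hence $|a_t|\le CK^{-d/2}\jb{\mu t^2\nu}^{-2}\jb{\mu t^{3/2}\eta}^{-3}$, and Schur's test gives
\[
\|A_t\|\le C\mu^{d+1}T^{2+3d/2}K^{-d/2}(\mu t^2)^{-1}(\mu t^{3/2})^{-d}=CK^{-2d-2}.
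\]

Altogether, $\E_q[\|J_Tv(t)\|^2]\lesssim K^{-2d-2}+K^6t^{-1/48}\le2K^{-2d-2}$, which proves the proposition.\qed

\section{Proof of Proposition \ref{P2}}\label{sec2}

We first bound a single coefficient.

\begin{lem}\label{coef}
For $q\ge2$ and $\e\in(0,1)$ there is $N$ such that, for $t\ge0$, $f\in\calH$ and every Schwartz function $\psi$,
\[
\E_q[\langle\psi,S(t)f\rangle]\lesssim\mu^\e\jb t^{-d-1+\e}\|\psi\|_{(N)}\|f\| .
\]
\end{lem}

\begin{proof}
Let $\calM(T,s)$ be the supremum of $\E_q[\|J_TS(s)f\|]$ over unit vectors $f\in\calH$. Then $\calM\le1$, and conditioning on an initial stretch of the medium shows that $\calM$ is nonincreasing in $s$. Fix $\delta\in(0,1/2)$ and put $\kappa=(1+\delta_0)(1+\delta)$. We claim that, for every $N'$,
\begin{equation}\label{rec}
\calM(T,s+T^{1+\delta_0})\lesssim T^{-\delta_0(d+1)}\calM(T^\kappa,s)+\mu^2T^{-N'}.
\end{equation}
Write $t_1=T^{1+\delta_0}$, $A=J_{T^\kappa}^*J_{T^\kappa}$, $v=S(s)f$ and $S'=S(s+t_1,s)$. Since $v\in\calH$,
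\[
v=\chi_0(\omega)Av+\chi_0(\omega)(1-A)v .
\]
The first part lies in $\calH'$, has norm at most $\|J_{T^\kappa}v\|$, and has Fourier support in $|\xi|\le T^{\kappa/2}\le t_1^{3/4}$. Proposition \ref{P1}, applied conditionally on $\mathcal F_s$, gives the first term in \eqref{rec}.

By duality, the second part contributes at most the Hilbert--Schmidt norm of $(1-A)S'^*\chi_0J_T^*$. The kernel of $\chi_0J_T^*$ in the physical variables is
\[
\check\chi_0(\tau-\tau')\,T^{d/2}\check\chi\big(\sqrt T(x-x')\big)\,w\Big(\frac{\tau'}{\mu T^2},\frac{x'}{\mu T^{3/2}}\Big),
\]
where $\check\chi_0$ and $\check\chi$ are the convolution kernels of the multipliers. Hence $\|Z\chi_0J_T^*\|_{HS}\lesssim T^{\deg Z}\mu^2T^{d+1}$ for every monomial $Z$. We apply \eqref{tail} and Lemma \ref{weights} to the images under $\chi_0J_T^*$ of an orthonormal basis, and sum the squares by Minkowski's inequality. This gives
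\[
\E_q\big[\|(1-A)S'^*\chi_0J_T^*\|_{HS}\big]\lesssim t_1^{-\delta n/2}\mu^2T^{d+1}
\]
for every $n$, and \eqref{rec} follows.

The lemma is trivial for bounded $t$. Fix an integer $n_0$ and set $T_j=t^{\kappa^{j-n_0}}$ for $0\le j\le n_0$. For large $t$ we have $\sum_{j<n_0}T_j^{1+\delta_0}\le n_0t^{1/(1+\delta)}\le t$. Iterating \eqref{rec} $n_0$ times, we obtain
\[
\calM(T_0,t)\lesssim(T_0/t)^{(d+1)\delta_0/(\kappa-1)}+\mu^2T_0^{-N'}.
\]
We choose $\delta$ small and $n_0$ large, so that the first term is at most $t^{-d-1+\e}$. Since $\calM\le1$, the second term may be replaced by its power $\e/2$. For large $N'$ this gives $\calM(T_0,t)\lesssim\mu^\e t^{-d-1+\e}$. Finally, by \eqref{tail},
\[
|\langle\psi,S(t)f\rangle|\le\|\psi\|\,\|J_{T_0}S(t)f\|+C_nT_0^{-n/2}|\psi|_{2n,1}\|f\|,
\]
and we take $n$ large.
\end{proof}

We turn to the proposition. By Lemma \ref{gal}, $H(g)=\E_q[\langle\psi,S(t)f_g\rangle]$ with $f_g=\pi(g')^*f\in\calH$. The function $f_g$ is a translate of $e^{i\omega P\cdot x}f$, and for fixed $P$ the translation vector is the image of $(\tau_0,x_0)$ under a measure-preserving affine map. For a multiplier $m(\xi)$, the norm $\|m(\xi)f_g\|=\|m(\xi+\omega P)f\|$ thus depends only on $P$, and
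\begin{equation}\label{boost}
\int\|m(\xi)f_g\|^2dP\le C\|m\|_{L^2(\R^d)}^2\|f\|^2 .
\end{equation}

Let $r=\jb t^{1/2+\e}$. We apply Lemma \ref{coef} to $\mathbf 1_{|\xi|\le r}f_g$, and pair the rest of $f_g$ with $S(t)^*\psi$ using Lemma \ref{weights}. For any $n$, and $N$ large enough,
\[
H(g)\lesssim\|\psi\|_{(N)}\Big(\mu^\e\jb t^{-d-1+\e}\|\mathbf 1_{|\xi|\le r}f_g\|+\jb t^{n/2}\big\||\xi|^{-n}\mathbf 1_{|\xi|>r}f_g\big\|\Big).
\]
By \eqref{boost}, the left-hand side of \eqref{H1} is
\[
\lesssim r^d\big(\mu^{2\e}\jb t^{-2d-2+2\e}+\jb t^{-2n\e}\big)\|\psi\|_{(N)}^2\|f\|^2 .
\]
As $2d+2-d/2=2\gamma$, taking $n$ large and renaming $\e$ proves \eqref{H1}.

Lemma \ref{weights} also gives $\E_q[\|\jb y^2\jb\xi^2S(t)^*\psi\|]\lesssim\mu^2\jb t^5\|\psi\|_{(N)}$. Therefore
\[
H(g)\lesssim\mu^2\jb t^5\|\psi\|_{(N)}\,\|\jb y^{-2}\jb\xi^{-2}f_g\| .
\]
We integrate the square first in $(\tau_0,x_0)$, using $\jb y^{-4}\in L^1(\R^{1+d})$, and then in $P$ by \eqref{boost}. This proves \eqref{H2}.\qed

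\section{Proof of Proposition \ref{P3}}\label{sec3}

Let $\|f\|=1$. By Lemma \ref{weights}, $S(s)f$ is almost surely a Schwartz function, so all point values below make sense. For an integer $n$ to be chosen, write
\[
S=\sum_{j<n}S^{(j)}+S^{(\ge n)},
\]
where $S^{(\ge j)}$ obeys the recursion \eqref{born} with $S^{(\ge0)}=S$. For a bounded linear functional $\ell$ on $\calH\cap H^2$, BDG and \eqref{cov} give
\begin{equation}\label{bdg}
\E_q\big[\ell S^{(\ge j)}(t)f\big]^2\le C\int_0^t\E_{q/2}\Big[\int\rho(p)\big|\ell\,G(t-s)\omega e^{ip\cdot x}S^{(\ge j-1)}(s)f\big|^2dp\Big]ds,
\end{equation}
and the same holds for $S^{(j)}$. Once the integral in $p$ is taken out of $\E_{q/2}$ by Minkowski's inequality, \eqref{bdg} can be iterated. We also use the identity $U(\sigma)e^{ip\cdot x}=e^{ip\cdot x}e^{i\sigma(p\cdot\xi+|p|^2/2)/\omega}U(\sigma)$. It implies that, for $t>s_1>\dots>s_j>s$,
\begin{equation}\label{comm}
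G(t-s_1)e^{ip_1\cdot x}G(s_1-s_2)\cdots e^{ip_j\cdot x}G(s_j-s)=e^{i(p_1+\dots+p_j)\cdot x}e^{i(Y\cdot\xi+c_0)/\omega}G(t-s),
\end{equation}
with $Y=\mu\sum_{i\le j}(t-s_i)p_i$ and a real number $c_0$ independent of $\omega$.

\paragraph{The terms of low order.} We iterate \eqref{bdg} down to $S^{(0)}$, starting with the evaluation at $y$. By \eqref{comm}, each frequency component of the resulting integrand is bounded in modulus by $Ce^{-ct}$ times that of $U(\mu t)f$, translated in $x$. On $\calH$, the inequalities of Bernstein and Minkowski give $\|v\|_q\le C\|v\|_{L^2_\omega L^q_x}$. Taking the $L^q$ norm in $y$, and decreasing $c$ to absorb the volume of the simplex, we find
\[
\E_q\big[\|S^{(j)}(t)f\|_q\big]\le C_je^{-ct}\|U(\mu t)f\|_{L^2_\omega L^q_x}.
\]

\paragraph{The remainder.} Let $V(y)=\E_q[S^{(\ge n)}(t)f(y)]^2$. We apply \eqref{bdg} $n$ times and keep the last integral, in $p=p_n$, inside the expectation. Put $r=t-s_n$ and $\sigma=\mu r$. At frequency $\omega$, the kernel of $U(\sigma)$ is a constant times $(\omega/\sigma)^{d/2}e^{-i\omega|x-x'|^2/2\sigma}$. The translation by $Y/\omega$ in \eqref{comm} multiplies it by $e^{-iY\cdot(x-x')/\sigma}e^{-i|Y|^2/2\omega\sigma}$. Since functions of $\omega$ commute with $S$, we obtain
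\begin{equation}\label{V}
V(y)\le C\int_{t>s_1>\dots>s_n>0}\int\E_{q/2}[Q(y)]\prod_{j<n}\rho(p_j)dp_j\;ds_1\cdots ds_n,
\end{equation}
where
\[
Q(\tau,x)=\sigma^{-d}\int\theta(p)^2\Big|\int e^{i(p+b)\cdot x'}v\Big(\tau-\frac{|x-x'|^2}{2\sigma},x'\Big)dx'\Big|^2dp,\qquad v=S(s_n)\tilde f .
\]
Here $b=Y/\sigma$ satisfies $|b|\le\sum_{j<n}|p_j|$. The function $\tilde f\in\calH$ is $f$ multiplied by a deterministic function of $\omega$ that depends neither on $p$ nor on $y$, and $\|\tilde f\|\le Ce^{-cr}$.

We estimate $Q$ in two ways. First, by Plancherel's theorem and Bernstein's inequality in $\tau$,
\begin{equation}\label{Q1}
Q(y)\le C\sigma^{-d}\int\sup_\tau|v(\tau,x')|^2dx'\le C(\mu r)^{-d}e^{-2cr}.
\end{equation}
Second, we use
\[
\int\theta(p)^2\Big|\int e^{ip\cdot x'}g(x')dx'\Big|^2dp=C\int\Big|\int\hat\theta(x')g(x_0+x')dx'\Big|^2dx_0,
\]
and substitute $x_0=x-\sigma P$. The time argument of $v$ becomes $\tau-\sigma|P|^2/2+P\cdot x'-|x'|^2/2\sigma$. As $v=\chi_0(\omega)v$, this gives
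\begin{equation}\label{Q2}
Q(\tau,x)=C\int\big|\big\langle\pi(\tau-\sigma|P|^2/2,\,x-\sigma P,\,P)\psi,\,v\big\rangle\big|^2dP,
\end{equation}
with the window
\[
\psi(\tau',x')=\hat\theta(x')\,e^{-ib\cdot x'}\,\check\chi_0\big(\tau'+|x'|^2/2\sigma\big)\in\calH',\qquad\|\psi\|_{(N)}\lesssim\jb b^N(1+1/r)^N .
\]

We apply Proposition \ref{P2} to \eqref{Q2}, at time $s_n=t-r$ and with $\e=2/q$. This fixes $N$, independently of $n$, and yields
\begin{align*}
\sup_y\E_{q/2}[Q(y)]&\lesssim\jb b^{2N}(1+1/r)^{2N}e^{-2cr}(\mu\jb t)^{2/q}\jb{t-r}^{-2\gamma},\\
\int\E_{q/2}[Q(y)]\,dy&\lesssim\jb b^{2N}(1+1/r)^{2N}e^{-2cr}(\mu\jb t)^{10}.
\end{align*}
In \eqref{V} the powers of $b$ are integrable against the $\rho(p_j)$, and the integration in $s_1,\dots,s_{n-1}$ produces the factor $r^{n-1}/(n-1)!$. For $n=2N+d+1$, this factor removes the singularity at $r=0$ from these two bounds and from \eqref{Q1}. With $\varkappa=\min(\mu^{-d/2},\jb t^{-\gamma})$, we conclude that
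\[
\sup_yV\lesssim(\mu\jb t)^{2/q}\varkappa^2,\qquad\int V\,dy\lesssim(\mu\jb t)^{10}.
\]
Since $\varkappa^{-2}\lesssim(\mu\jb t)^5$,
\[
\E_q\big[\|S^{(\ge n)}(t)f\|_q\big]=\Big(\int V^{q/2}dy\Big)^{1/q}\le(\sup V)^{\frac12-\frac1q}\Big(\int V\,dy\Big)^{1/q}\lesssim(\mu\jb t)^{16/q}\varkappa .
\]
Adding the terms of low order proves the proposition.\qed

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{final}

We return to $\mu=1$. Fix $q\ge\max(2000,2k)$ and $\alpha=1/100$, and define
\[
\|v\|_X:=\int_0^\infty\jb z^\alpha\|v(z)\|_q\,dz+\Big(\int_0^\infty\jb z^{2\alpha}\|v(z)\|_4^2\,dz\Big)^{1/2}.
\]

\begin{lem}\label{stri}
There are an integer $N\ge1$ and a constant $C$ such that $\E_q[\|S(\cdot)\partial_\tau f\|_X]\le C\|\jb\omega^Nf\|$ for all $f$.
\end{lem}

\begin{proof}
Let $1/a=\frac d2(\frac12-\frac1q)$, so that $2<a\le5$. The Strichartz inequality \cite{KT} states that $\|e^{it\Delta}g\|_{L^a_tL^q_x}\le C\|g\|_{L^2_x}$. With Minkowski's inequality it gives, for $f\in\calH$,
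\[
\|U(\mu t)f\|_{L^a_tL^2_\omega L^q_x}\le C\mu^{-1/a}\|f\|\lesssim\mu^{-1/5}\|f\| .
\]
Moreover $\min(\mu^{-d/2},\jb t^{-\gamma})\le\mu^{-d/5}\jb t^{-3\gamma/5}\lesssim\mu^{-1/5}\jb t^{-21/20}$, and $\frac{21}{20}-\frac8{15}-\frac{16}q>\frac12$. Proposition \ref{P3} and Minkowski's inequality thus yield
\[
\E_q\big[\|\jb t^{8/15}S_\mu(t)f\|_{L^2_tL^q_y}\big]\lesssim\mu^{-1/5+16/q}\|f\|,
\]
first for Schwartz functions and then, by density, on all of $\calH$.

For general $f$ let $f_\lambda=\mathbf 1_{\lambda\le|\omega|<2\lambda}f$, with $\lambda$ dyadic. If $\lambda\le1$, we have $\jb z\le\lambda^{-2}\jb{\lambda^2z}$, and \eqref{scale} gives
\[
\E_q\big[\|\jb z^{8/15}S(z)\partial_\tau f_\lambda\|_{L^2_zL^q_y}\big]\le C\lambda\cdot\lambda^{\frac12-\frac1q}\cdot\lambda^{-1-\frac{16}{15}}\cdot\lambda^{\frac35-\frac{48}q}\|f_\lambda\|=C\lambda^{\frac1{30}-\frac{49}q}\|f_\lambda\| .
\]
The exponent is positive. If $\lambda\ge1$, the same quantity is at most $C\lambda^{N-1}\|f_\lambda\|$ for some $N$. Summing over $\lambda$, we find that $v=S(\cdot)\partial_\tau f$ satisfies
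\[
\E_q[\mathcal Y]\le C\|\jb\omega^Nf\|,\qquad\mathcal Y:=\|\jb z^{8/15}v\|_{L^2_zL^q_y}.
\]
The first part of $\|v\|_X$ is at most $C\mathcal Y$. For the second, $\|v(z)\|_4^2\le\|v(z)\|_q^\kappa\|\partial_\tau f\|^{2-\kappa}$ with $\kappa=q/(q-2)\in(1,2)$. Since $\frac8{15}-2\alpha>\frac12$, H\"older's inequality bounds it by $C\mathcal Y^{\kappa/2}\|\partial_\tau f\|^{1-\kappa/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $N$ be as in Lemma \ref{stri} and $\vartheta=\alpha/16$. For $M>N$ large enough, the Gagliardo--Nirenberg inequalities give
\[
\|g\|_{W^{1,\infty}}\le C\|g\|_q^{1-\vartheta}\|g\|_{H^{M-1}}^\vartheta,\qquad\|g\|_{W^{N,4}}\le C\|g\|_4^{1-\vartheta}\|g\|_{H^{M-1}}^\vartheta .
\]
We apply them to $g(\tau,x)=u(z,\tau,x/\jb z)$, for which $\|g\|_r=\jb z^{d/r}\|u\|_r$ and $\|g\|_{H^{M-1}}\le C\jb z^{d/2}\calN_M$. With $F(z)=\|\jb\omega^N(u^2)\|$ and Young's inequality, this gives
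\begin{align*}
\|u\|_\infty+\Lambda&\le C\jb z^{2/q+\vartheta}\|u\|_q^{1-\vartheta}\calN_M^\vartheta\le C\big(\jb z^\alpha\|u\|_q+\jb z^{-2}\calN_M\big),\\
\jb z^\alpha F&\le C\jb z^{\alpha+\vartheta}\|u\|_4^{2-2\vartheta}\calN_M^{2\vartheta}\le C\big(\jb z^{2\alpha}\|u\|_4^2+\jb z^{-2}\calN_M^2\big).
\end{align*}
The process $E(z)=\|\mathbf 1_{[0,z]}u\|_X+\sup_{[0,z]}\calN_M$ is adapted, continuous and nondecreasing on $[0,z_*)$. We have just shown that
\begin{equation}\label{ctrl}
\int_0^z(\|u\|_\infty+\Lambda)\,ds\le CE(z),\qquad\int_0^z\jb s^\alpha F\,ds\le CE(z)^2 .
\end{equation}

We may assume that $\e:=\|\phi_0\|_{H^M}=E(0)$ lies in $(0,1)$. Let $\zeta$ be the first time when $E$ reaches $\sqrt\e$, with $\zeta=z_*$ if there is none. By \eqref{ctrl}, $\int_0^\zeta\Lambda\le C$. Hence, by Proposition \ref{local}, $\zeta<\infty$ implies $\zeta<z_*$ and $E(\zeta)=\sqrt\e$. Lemma \ref{energy} also gives
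\[
\E_q\big[\sup_{z<\zeta}\calN_M\big]\le C\e .
\]

Next, put $Y_s=\mathbf 1_{s<\zeta}\jb s^\alpha F(s)$, so that $\int_0^\infty Y_s\,ds\le C\e$ almost surely. Define $\Xi_s\ge0$ by
\[
\mathbf 1_{s<\zeta}\big\|\mathbf 1_{(s,\infty)}S(\cdot,s)\partial_\tau(u^2)(s)\big\|_X=Y_s\,\Xi_s,
\]
with $\Xi_s=0$ if $Y_s=0$. The propagator $S(s+\cdot,s)$ is independent of $\mathcal F_s$, and $\jb{s+r}\le2\jb s\jb r$. Lemma \ref{stri} therefore gives $\E[\Xi_s^q\,|\,\mathcal F_s]\le C$. By H\"older's inequality,
\[
\E\Big(\int_0^\infty Y_s\Xi_s\,ds\Big)^q\le(C\e)^{q-1}\,\E\int_0^\infty Y_s\Xi_s^q\,ds\le C\e^q .
\]
Inserting this and Lemma \ref{stri} into \eqref{duh}, we get $\E_q[\|\mathbf 1_{[0,\zeta)}u\|_X]\le C\e$. Thus $\E_q[\sup_{z<\zeta}E(z)]\le C\e$, and Markov's inequality gives
\[
\Pro(\zeta<\infty)\le C\e^{q/2}\le C\e^k .
\]
On $\{\zeta=\infty\}$ the solution is global, and \eqref{ctrl} gives the stated integrability. It also shows that
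\[
u_+=\partial_\tau\phi_0+\frac12\int_0^\infty S(s)^*\partial_\tau(u^2)(s)\,ds
\]
converges in $L^2$. By \eqref{duh}, $\|u(z)-S(z)u_+\|\le\int_z^\infty F\,ds\to0$. This proves the first statement.

For the second, let $\phi$ solve \eqref{pot} with a field $B$ of covariance $\ell^{-2}R(\cdot/\ell)$. Then $\ell^2\phi(\ell^2z,\tau,\ell x)$ solves \eqref{pot} with the field $B(\ell^2z,\ell x)$, whose covariance is $R$. The $H^M$ norm of its initial value is at most $\ell^{2-d/2}\|\phi_0\|_{H^M}$, and the first statement applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We split $f$ smoothly into finitely many dyadic bands and use \eqref{scale}. For every $q\ge2$, Proposition \ref{P3} and Lemma \ref{weights} give
\[
\E_q[\|S(z)f\|_q]\le C\jb z^{-\gamma+16/q},\qquad\E_q[\|S(z)f\|_{H^2}]\le C\jb z .
\]
In dimension $1+d\le3$ we have $\|v\|_\infty\le C\|v\|_q^{1-\vartheta}\|v\|_{H^2}^\vartheta$ for some $\vartheta\le6/q$. The upper bound follows by taking $q$ large.

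For the lower bound, let $z\ge1$ and $K\ge1$. By Lemma \ref{weights}, the expected energy outside the box $\{|\tau|\le Kz^2,\ |x|\le Kz^{3/2}\}$ is at most $CK^{-2}$. With probability at least $1-CK^{-2}$, the box thus contains half of the conserved energy $\|f\|^2$. Its volume is $CK^{1+d}z^{2\gamma}$, so on this event $\|S(z)f\|_\infty\ge cK^{-(1+d)/2}z^{-\gamma}$.
\end{proof}

\section{Proof of Proposition \ref{break}}\label{secbreak}

We first locate the support of the solution. For $z\ge0$ the symbol of $U(z)$ is bounded and analytic in $\operatorname{Im}\omega<0$. By the Paley--Wiener theorem, $\mathbf 1_{\tau<a}U(z)=\mathbf 1_{\tau<a}U(z)\mathbf 1_{\tau<a}$ for every $a$. On the line, the identity $\int g'^4=-3\int gg'^2g''$ gives $\|g'\|_{L^4}^2\le3\|g''\|_{L^\infty}\|g\|_{L^2}$. By a higher-order reflection, the same inequality holds on a half-line with another constant. Duhamel's formula then yields
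\[
\|\mathbf 1_{\tau<a}\phi(z)\|\le\|\mathbf 1_{\tau<a}\phi_0\|+C\int_0^z\|\partial_\tau u\|_\infty\|\mathbf 1_{\tau<a}\phi\|\,ds .
\]
Hence $\phi(z)$ vanishes on $\{\tau<a\}$ whenever $\phi_0$ does.

Let $\phi_0$ be supported in $\{|\tau|\le r,\ |x|\le r\}$. We apply this observation to the solutions $\phi(z,\tau+P\cdot x+z|P|^2/2,\,x+zP)$. It shows that $\tau\ge P\cdot x-z|P|^2/2-r(1+|P|)$ on the support of $\phi(z)$, for every $P$. The choice $P=x/(1+z)$ gives
\[
\tau\ge\frac{|x|^2}{2(1+z)}-r-\frac{r^2}2,\qquad\text{so that}\qquad\int_{\operatorname{supp}\phi(z)}e^{-\tau}dy\le C(1+z)^{d/2}.
\]
The quantity $I(z)=\int e^{-\tau}u\,dy=\int e^{-\tau}\phi\,dy$ is therefore well defined. From $\partial_zu=\frac12\Delta_x\phi+\frac12\partial_\tau(u^2)$ and the Cauchy--Schwarz inequality,
\[
I'(z)=\frac12\int e^{-\tau}u^2\,dy\ge c\,(1+z)^{-d/2}I(z)^2 .
\]
Since $I(0)\ge0$ and $I'(0)>0$, we have $I(z)>0$ for $z>0$. As $(1+z)^{-d/2}$ is not integrable for $d\le2$, the function $I$ cannot remain finite on $[0,\infty)$. Thus $z_*<\infty$.\qed

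\end{document}
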